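\documentclass[oneside,11pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}

\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[chapter]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{case}{Case}

\title{Knotted Punctured Lines in Complex Three-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Kaliman~\cite{Ka91} and Srinivas~\cite{Sr}, a smooth affine
curve embeds in $\CC^N$ in only one way, up to polynomial automorphisms, once
$N\ge4$. In $\CC^3$ the embedding is still unique up to holomorphic
automorphisms. Fedorov~\cite{Fe} has recently shown that algebraic uniqueness
in $\CC^3$ fails for every non-rational curve. His theorem requires non-trivial
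zero-cycles, so it does not apply to $\CC^*$ or to any other rational curve.

This paper settles the problem for $\CC^*$, and for the line with any finite
non-empty set of points removed. Each of these curves has continuum many closed
embeddings in $\CC^3$ with pairwise inequivalent images, and its embeddings
have moduli of arbitrarily large dimension. The examples are explicit. They are
distinguished by a Vassiliev class of order 2, defined by a count on the
configuration space of four points on a real arc running between two punctures.
\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Motivation}

Let $C$ be a smooth connected affine curve over $\CC$. An \emph{embedding} of
$C$ will mean a closed algebraic embedding $f:C\to\CC^N$. Two embeddings $f$
and $g$ are \emph{equivalent} if $f=\varphi\circ g$ for a polynomial
automorphism $\varphi$ of $\CC^N$. Their \emph{images} are equivalent if
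$f(C)=\varphi(g(C))$ for some such $\varphi$, which is a weaker condition. The
embedding problem asks whether all embeddings of $C$ are equivalent. See
Kraft~\cite{Kr} for a survey.

For $N\ge4$ the answer is yes~\cite{Ka91,Sr}. For $N=2$ it is yes for the
line~\cite{AM,Su}, but already no for $\CC^*$~\cite{SY1}. The difficult
dimension is $N=3$. There any two embeddings differ by a holomorphic
automorphism (Kaliman~\cite{Ka15}, Feller and Stampfli~\cite{FS}), so neither
the topology nor the complex analysis of the pair $(\CC^3,f(C))$ can tell them
apart. Shpilrain and Yu~\cite{SY2} found inequivalent embeddings of a singular
curve in $\CC^3$, and suggested that smooth irreducible examples should exist
as well.

The closest earlier result is due to Fedorov~\cite{Fe}. He shows that a smooth
affine variety $X$ of dimension $d$ with $\mathrm{CH}_0(X)\otimes\QQ\ne0$ has
uncountably many embeddings in $\CC^{2d+1}$ with inequivalent images. This
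covers all non-rational curves. On a rational affine curve every point is the
divisor of a function, so $\mathrm{CH}_0$ vanishes and another invariant is
needed.

\section{Real Knots}

Over the real numbers there is an easy invariant. Suppose that
$f:\CC^*\to\CC^3$ has real coefficients. The image of the positive real axis is
then an arc in $\RR^3$ with both ends at infinity. It may be knotted, and if it
is, no real automorphism can straighten it. Shastri~\cite{Sh} used this
observation to construct inequivalent real embeddings of the line.

A complex automorphism moves the arc around in $\CC^3=\RR^6$, where every arc
is unknotted, and the invariant seems to be lost.

\section{Complex Curves}

It is not entirely lost, because a \emph{family} of arcs in $\RR^6$ can be
knotted. A double point of an arc can be resolved in an $S^3$ of ways. Two
double points give a family parametrized by $S^3\times S^3$, and this family is
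homologically non-trivial when the double points are interlaced along the arc.
On the other hand, an equivalence between curves with transcendental
coefficients is really an equivalence between families of curves. Combining
these two facts gives the main result.

\begin{theorem}
Let $\Sigma\subset\CC$ be finite and non-empty, and let $C=\CC\setminus\Sigma$.
\begin{enumerate}
\item There are continuum many embeddings of $C$ in $\CC^3$ whose images are
pairwise inequivalent.
\item For every $m\ge1$ there is a family of embeddings $f_u:C\to\CC^3$,
parametrized by a dense Zariski open subset of $\CC^{6m}$, with the following
property. For $u$ outside a countable union of hypersurfaces, $f_u$ is
equivalent to $f_{u'}$ for only countably many $u'$.
\item Let $P$ be a monic quartic and $L$ a cubic whose eight free coefficients
are algebraically independent over $\QQ$. Then
\begin{equation}\label{eq:example}
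t\longmapsto\bigl(P(t)/t,\;P(t),\;L(t)\bigr)
\end{equation}
is an embedding of $\CC^*$, and no polynomial automorphism of $\CC^3$ takes its
image to the hyperbola $\{xy=1,\ z=0\}$.
\end{enumerate}
\end{theorem}

Together with Fedorov's theorem, this shows that \emph{every smooth connected
affine curve other than the line has uncountably many inequivalent embeddings
in $\CC^3$}. The line itself is not treated here, since the arc has to run
between two different ends of the curve. The proof also needs transcendental
coefficients, and does not distinguish embeddings defined over
$\overline{\QQ}$.

The topological ingredients have a history. Knot invariants were obtained from
direction maps on configuration spaces by Bott and Taubes~\cite{BT}, and
D.~Thurston~\cite{Th} expressed them as counts of configurations with
constrained directions. The particular count I use is that of alternating
quadrisecants. Budney, Conant, Scannell and Sinha~\cite{BCSS} showed that it
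gives the order 2 Vassiliev invariant in $\RR^3$, and Budney~\cite{Bu} treated
families of long knots in higher dimensions. The cycles obtained by resolving
double points go back to Cattaneo, Cotta-Ramusino and Longoni~\cite{CCL}. I
need these ideas for arcs whose endpoints are free to move, so I prove the
required statements in full. What is new is their application to the curves in
the theorem.

Chapter~\ref{ch:class} attaches a class $v$ of degree 6 to a family of arcs in
a ball, and shows that families of diffeomorphisms preserve it.
Chapter~\ref{ch:double} evaluates $v$ on resolutions of double points.
Chapter~\ref{ch:infinity} shows that an algebraic family of automorphisms of
$\CC^3$ preserves $v$, after a hypersurface is removed from the parameter
space. Chapter~\ref{ch:proof} constructs a family of embeddings in which $v$
survives the removal of any hypersurface, and deduces the theorem.

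\chapter{Counting on Configuration Space}\label{ch:class}

Throughout, cohomology has rational coefficients, $D$ is the closed unit ball
in $\RR^6$, and $T$ is a compact smooth manifold, possibly with corners.

\begin{definition}
An \emph{arc} is a smooth embedding $a:[0,1]\to D$ with
$a^{-1}(\partial D)=\{0,1\}$. A \emph{family of arcs} over $T$ is a smooth map
$(y,t)\mapsto a_y(t)$ on $T\times[0,1]$ such that each $a_y$ is an arc.
\end{definition}

\section{The Class}

Let $C_4=\{0<t_1<t_2<t_3<t_4<1\}$, an oriented copy of $\RR^4$. Given a family
of arcs, put $x_i=a_y(t_i)$ and define
\begin{equation}
\phi_{ij}=\frac{x_j-x_i}{|x_j-x_i|},\qquad
\Phi=(\phi_{31},\phi_{14},\phi_{42}):T\times C_4\to(S^5)^3 .
\end{equation}
Let $\Delta\subset(S^5)^3$ be the small diagonal, which has codimension 10, and
let $Q=\Phi^{-1}(\Delta)$. So $Q$ consists of the configurations whose points
lie on a line in the order
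\begin{equation}\label{eq:order}
x_3,\ x_1,\ x_4,\ x_2 .
\end{equation}
The reason for choosing this order is that no face of the configuration space
can contribute.

\begin{proposition}\label{prop:compact}
The set $Q$ is compact.
\end{proposition}
\begin{proof}
The $a_y$ form a compact family of immersions. Hence there is a $\delta>0$ such
that, whenever $s_1<s_2<s_3\le s_1+\delta$, the chords $a_y(s_2)-a_y(s_1)$ and
$a_y(s_3)-a_y(s_2)$ have positive inner product. If three such points are
collinear, $a_y(s_2)$ is the middle one. In the order~\eqref{eq:order}, $x_2$
is not between $x_1$ and $x_3$, and $x_3$ is not between $x_2$ and $x_4$.
Therefore
\begin{equation}\label{eq:gap}
t_3-t_1>\delta,\qquad t_4-t_2>\delta
\end{equation}
on $Q$.

In particular $t_4-t_1>\delta$. Since the $a_y$ are embeddings, $|x_4-x_1|$ has
a positive lower bound on $Q$. Each of the segments $[x_1,x_2]$, $[x_2,x_3]$
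and $[x_3,x_4]$ contains $[x_1,x_4]$, so the differences $t_{i+1}-t_i$ have a
positive lower bound too.

A limit point of $Q$ in $T\times[0,1]^4$ therefore gives four distinct
collinear points in the order~\eqref{eq:order}. The points $x_1$ and $x_4$ are
interior to a segment in $D$, so they are not on $\partial D$. Thus $t_1>0$ and
$t_4<1$, and the limit point is in $Q$.
\end{proof}

\begin{definition}
Let $\tau\in H^{10}\bigl((S^5)^3,(S^5)^3\setminus\Delta\bigr)$ be the Thom
class. The class $v(a)\in H^6(T)$ is the image of $\Phi^*\tau$ under
\begin{equation}
H^{10}\bigl(T\times C_4,(T\times C_4)\setminus Q\bigr)\longrightarrow
H^{10}_c(T\times C_4)\cong H^6(T).
\end{equation}
\end{definition}

If $T$ is a closed oriented 6-manifold, the value of $v(a)$ on $T$ is, up to a
fixed sign, the intersection number of $\Phi$ with $\Delta$. The definition
commutes with pullback along smooth maps $T'\to T$. Applying this to families
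over $T\times[0,1]$ shows that homotopic families have the same class. In
particular, increasing reparametrizations of the arcs don't change it.

\section{Invariance}

Although $v$ is defined using straight lines, it is insensitive to
diffeomorphisms. It is important that these are not required to fix the
boundary.

\begin{proposition}\label{prop:diffeo}
Let $a$ be a family of arcs which all miss some point $p\in\partial D$. Let
$\psi_y$, $y\in T$, be a smooth family of diffeomorphisms of $D$. Then the
family $\psi_y\circ a_y$ has the same class as $a$.
\end{proposition}
\begin{proof}
First suppose that every $\psi_y$ lies in $O(6)$. An element $\rho\in O(6)$
preserves $\Delta$. It multiplies the orientations of both $(S^5)^3$ and
$\Delta$ by $\det\rho$, so it preserves the normal orientation. By uniqueness
of the Thom class, the action map $O(6)\times(S^5)^3\to(S^5)^3$ pulls $\tau$
back to $1\times\tau$. Since $\Phi$ is equivariant, the class is unchanged.

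In general, put $o=-p$. Let $\rho_y\in O(6)$ take $o$ to $\psi_y(o)$, and act
on the tangent space of $\partial D$ at $o$ by the orthogonal factor in the
polar decomposition of $d(\psi_y|_{\partial D})$. This depends smoothly on $y$.
By the first paragraph we may replace $\psi_y$ by $\rho_y^{-1}\psi_y$.

Use a M\"obius transformation to identify $D\setminus\{p\}$ with the half-space
$\RR^5\times[0,\infty)$, taking $o$ to $0$. In these coordinates $\psi_y$ fixes
$0$, and its derivative there has the form
\[
\begin{pmatrix}A&b\\0&c\end{pmatrix},
\qquad A\text{ symmetric positive definite},\quad c>0 .
\]
Near $0$, the maps $\psi_y^s=(1-s)\psi_y+s\,\mathrm{id}$, for $0\le s\le1$,
preserve the interior and the boundary of the half-space. Their derivatives at
$0$ are invertible. By compactness they are all embeddings on one small
half-ball $U$ about $0$.

The arcs $a_y$ lie in a compact part of the half-space, so the rescaled arcs
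$\lambda a_y$ lie in $U$ for small $\lambda>0$. Varying $\lambda$, then $s$,
then $\lambda$ again gives homotopies of families of arcs
\[
\psi_y\circ a_y\;\simeq\;\psi_y\circ(\lambda a_y)\;\simeq\;\lambda a_y
\;\simeq\;a_y .\qedhere
\]
\end{proof}

\chapter{Double Points}\label{ch:double}

This chapter computes the weight system of $v$. For long knots the
corresponding calculation is in~\cite{Bu}.

\begin{definition}\label{def:resolution}
Let $B$ be a ball about $0$ in $\RR^4$, and let $p_j<q_j$, for $1\le j\le n$,
be $2n$ distinct points of $(0,1)$. A \emph{resolution} is a smooth family of
immersions $a_w:[0,1]\to D$, indexed by $w=(w_1,\dots,w_n)\in B^n$, with
$a_w^{-1}(\partial D)=\{0,1\}$ and the following two properties.
\begin{enumerate}
\item For $s<t$, we have $a_w(s)=a_w(t)$ exactly when $(s,t)=(p_j,q_j)$ and
$w_j=0$ for some $j$.
\item The derivative of $a_w(s)-a_w(t)$ with respect to $(w_j,s,t)$, taken at
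$w=0$ and $(s,t)=(p_j,q_j)$, is an isomorphism
$\Lambda_j:\RR^4\times\RR^2\to\RR^6$.
\end{enumerate}
The $i$th and $j$th double points are \emph{interlaced} if exactly one of
$p_j,q_j$ lies between $p_i$ and $q_i$.
\end{definition}

Restricting each $w_j$ to a sphere about $0$ gives a family of arcs over
$(S^3)^n$. Up to homotopy it does not depend on the radii. Let
$\sigma_j\in H^3((S^3)^n)$ be the fundamental cohomology class of the $j$th
factor.

\begin{proposition}\label{prop:weight}
The class of this family is $v=\sum_{i<j}e_{ij}\,\sigma_i\sigma_j$, where
$e_{ij}=\pm1$ if the $i$th and $j$th double points are interlaced, and
$e_{ij}=0$ otherwise.
\end{proposition}

The proof occupies the rest of the chapter.

\section{Preliminaries}

The coefficient $e_{ij}$ is the value of $v$ on the product of the $i$th and
$j$th spheres, with the other $w_l$ fixed and non-zero. Choose these $w_l$
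small enough that property 2 persists. This reduces the problem to $n=2$.
Number the double points so that $p_1<p_2$.

Let $\Gamma$ be the image of $a_0$, and let $X_1,X_2$ be its double points. By
property 2, the two tangent lines at $X_j$ are distinct. Let $\Pi_j$ be the
affine plane containing them. We may assume that
\begin{enumerate}
\item[(i)] no three distinct points of $\Gamma$ are collinear, and
\item[(ii)] $\Pi_j$ meets $\Gamma$ only at $X_j$.
\end{enumerate}
Indeed, triples of distinct points of $\Gamma$ depend on at most 3 parameters,
and collinearity has codimension 5. Points of $\Gamma\setminus\{X_j\}$ depend
on one parameter, and lying on $\Pi_j$ has codimension 4. By multijet
transversality, (i) and (ii) hold after $\Gamma$ is moved by a suitable
diffeomorphism of $D$ close to the identity. Composing the whole family with
this one diffeomorphism preserves Definition~\ref{def:resolution} and the
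homotopy class of the family.

\section{Locating the Quadrisecants}

Take $|w_1|=|w_2|=r$, and let $Q_r$ be the set $Q$ for this family. Consider a
sequence of points of $Q_r$, with $r\to0$, along which $t_i\to t_i^*$. Put
$x_i^*=a_0(t_i^*)$. These points lie on a line, weakly in the
order~\eqref{eq:order}. The proof of~\eqref{eq:gap} used only a compact family
of immersions, so $t_1^*\ne t_3^*$ and $t_2^*\ne t_4^*$.

\begin{case}
$x_1^*\ne x_4^*$.
\end{case}
By (i), $x_3^*=x_1^*$ and $x_2^*=x_4^*$. So $(t_1^*,t_3^*)$ and $(t_2^*,t_4^*)$
are the parameters of two different double points. The double points are
therefore interlaced, and $t^*=(p_1,p_2,q_1,q_2)$.

\begin{case}
$x_1^*=x_4^*$.
\end{case}
This case cannot occur. We would have $(t_1^*,t_4^*)=(p_j,q_j)$ for some $j$,
and by (i) one of $x_2^*,x_3^*$ would also equal $X_j$. Suppose $x_3^*=X_j$.
Since $t_3^*\ne t_1^*$, we get $t_3^*=q_j$. The quadrisecant lines pass through
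$x_3$ and $x_4$, so they converge to the tangent line at $q_j$. This line
contains $x_2^*$, so $x_2^*=X_j$ by (ii). Since $t_2^*\ne t_4^*$, we get
$t_2^*=p_j$. But the quadrisecant lines pass through $x_1$ and $x_2$, so they
also converge to the tangent line at $p_j$, a contradiction. The argument
starting from $x_2^*=X_j$ is symmetric.

\medskip
If the double points are not interlaced, it follows that $Q_r$ is empty for
small $r$, and $e_{12}=0$.

\section{The Local Count}

Suppose now that the double points are interlaced. Let $J\subset C_4$ be the
closed cube of half-width $\eta$ centered at $(p_1,p_2,q_1,q_2)$. We take
$\eta$ small, and then $r$ much smaller. By the last section, $Q_r$ lies in the
interior of $Z=S^3\times S^3\times J$. Use the coordinates
\[
\xi_1=(w_1,\,t_1-p_1,\,t_3-q_1),\qquad \xi_2=(w_2,\,t_2-p_2,\,t_4-q_2).
\]
The difference $x_1-x_3$ vanishes when $\xi_1=0$, whatever the value of $w_2$,
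and similarly for $x_2-x_4$. So on $Z$ we have
\[
x_1-x_3=\Lambda_1\xi_1+O(\eta|\xi_1|),\qquad
x_2-x_4=\Lambda_2\xi_2+O(\eta|\xi_2|).
\]
Let $e$ be the unit vector pointing from $X_1$ to $X_2$. Then $\Phi$ is within
$O(\eta)$ of the map
\[
\Phi_0=\left(\frac{\Lambda_1\xi_1}{|\Lambda_1\xi_1|},\;e,\;
\frac{\Lambda_2\xi_2}{|\Lambda_2\xi_2|}\right).
\]

On $\partial Z$, one of the $\xi_j$ has an $\RR^2$ component of length at least
$\eta$. The direction of $\Lambda_j\xi_j$ is then within $O(r/\eta)$ of a
direction parallel to $\Pi_j$. By (ii), $e$ is not parallel to $\Pi_j$. So
$\Phi_0(\partial Z)$ stays a fixed distance from $\Delta$, and the short
geodesic homotopy from $\Phi$ to $\Phi_0$ avoids $\Delta$ on $\partial Z$. The
two maps therefore have the same intersection number with $\Delta$.

Finally, $\Phi_0$ lands in $\Delta$ exactly when each $\xi_j$ lies on the
positive ray spanned by $\Lambda_j^{-1}e$. This ray is not contained in
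$\{w_j=0\}$, again by (ii). It crosses the cylinder $|w_j|=r$ once,
transversally, at distance $O(r)$ from the origin. So $\Phi_0$ meets $\Delta$
transversally at exactly one point of $Z$, and $e_{12}=\pm1$. This proves
Proposition~\ref{prop:weight}.

\chapter{The Sphere at Infinity}\label{ch:infinity}

From now on $C=\CC\setminus\Sigma$. After an affine change of coordinate we may
assume that $0\in\Sigma$ and that $\Sigma$ contains no positive real number.
The ray $(0,\infty)$ then lies in $C$ and joins two of its ends.

\section{Arcs from Curves}\label{sec:arcs}

Let $g_y:C\to\CC^3$, $y\in T$, be regular maps. Assume that they lie in a
finite-dimensional space of such maps and depend smoothly on $y$. I'll say that
the family has \emph{steady ends} if the pole orders of the vector $g_y$ at $0$
and at $\infty$ are positive and independent of $y$.

In that case the leading Laurent coefficients never vanish. So there is a
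$t_0\in(0,1)$ such that, for every $y$, the derivative of $|g_y(t)|^2$ is
negative on $(0,t_0]$ and positive on $[1/t_0,\infty)$. For large $M$ the set
\[
\{t>0:|g_y(t)|\le M\}
\]
is thus a closed interval with $[t_0,1/t_0]$ in its interior, and its endpoints
depend smoothly on $y$. Parametrize it increasingly by $[0,1]$, smoothly in
$y$, and independently of $y$ on the part that covers $[t_0,1/t_0]$.

If each $g_y$ is an injective immersion \emph{on the ray}, then $g_y/M$ becomes
a family of arcs in $D$. Different choices give homotopic families, so we get a
well-defined class
\[
v(g)\in H^6(T),
\]
which commutes with pullback.

\section{Families of Automorphisms}

A polynomial automorphism does not preserve round balls, so we have to compare
two different neighborhoods of infinity. For a single variety this kind of
comparison is standard; see Durfee~\cite{Du}. We need it uniformly in a family,
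and this is where a hypersurface of parameters must be discarded.

\begin{lemma}\label{lem:critical}
Let $Y$ be an irreducible complex variety and let
$(y,x)\mapsto(y,\varphi_y(x))$ be an algebraic automorphism of $Y\times\CC^3$.
For $0\le s\le1$, put
\[
h_{y,s}(x)=(1-s)\log(1+|x|^2)+s\log(1+|\varphi_y(x)|^2).
\]
There is a smooth dense Zariski open set $Y^\circ\subset Y$ such that, as $y$
ranges over any compact subset of $Y^\circ$ and $s$ over $[0,1]$, the critical
points of the functions $h_{y,s}$ stay in a bounded subset of $\CC^3$.
\end{lemma}
\begin{proof}
We may assume $Y$ is smooth. Embed $Y\times\CC^3$ in $Y\times\PP^3\times\PP^3$
by $(y,x)\mapsto(y,x,\varphi_y(x))$ and take the closure. Hironaka's resolution
of singularities~\cite{Hi} gives a smooth variety $W$, proper over $Y$, that
contains $Y\times\CC^3$ as the complement of a simple normal crossing divisor
$E$. The identity and $\varphi$ extend to morphisms
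$\pi_0,\pi_1:W\to Y\times\PP^3$. By generic smoothness, there is a dense open
set $Y^\circ$ over which $W$ and all intersections of components of $E$ are
smooth.

The set $Y\times\CC^3\subset W$ is dense in $\pi_i^{-1}(Y\times\CC^3)$. It is
also closed there, because $\pi_i$ maps it isomorphically, hence properly, onto
$Y\times\CC^3$. The two sets are therefore equal. In other words, the pullback
by $\pi_i$ of the plane at infinity has support exactly $E$.

Near a point of $E$ over $Y^\circ$, choose holomorphic coordinates
$(y,z_1,z_2,z_3)$ in which the point has $z=0$ and $E=\{z_1\cdots z_l=0\}$. By
the previous paragraph, for $i=0,1$ we have
\[
h_{y,i}=-\sum_{k=1}^l\mu_{ik}\log|z_k|^2+(\text{a smooth function}),
\]
with all $\mu_{ik}>0$. Hence
\[
z_1\frac{\partial h_{y,s}}{\partial z_1}
=-(1-s)\mu_{01}-s\mu_{11}+O(|z_1|),
\]
which is non-zero near the point for all $s$. So the critical points avoid a
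neighborhood of $E$. Since $W$ is proper over $Y$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:algebraic}
With this notation, let $T$ be a closed manifold mapped smoothly to $Y^\circ$.
Let $f$ and $g$ be families of embeddings of $C$ over $T$, with steady ends,
such that $f_y=\varphi_y\circ g_y$. Suppose that, for all large $M$, some point
of $\partial D$ is missed by all the arcs of $f$. Then $v(f)=v(g)$.
\end{proposition}
\begin{proof}
The functions $h_{y,s}$ tend to infinity with $x$, uniformly for
$(y,s)\in T\times[0,1]$. For large $M$, consider
\[
D_{y,s}=\{h_{y,s}\le\log(1+M^2)\},\qquad
A_{y,s}=D_{y,s}\cap g_y\bigl((0,\infty)\bigr).
\]
By Lemma~\ref{lem:critical}, each $D_{y,s}$ is a compact manifold bounded by a
regular level set. Both $|g_y(t)|^2$ and $|f_y(t)|^2$ have negative derivative
near $t=0$ and positive derivative near $t=\infty$, uniformly in $y$. The same
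is then true of $h_{y,s}(g_y(t))$. So $A_{y,s}$ is an interval meeting
$\partial D_{y,s}$ transversally at its endpoints.

By Ehresmann's theorem, the pairs $(D_{y,s},A_{y,s})$ form a smooth bundle of
pairs over $T\times[0,1]$. Its restrictions to $s=0$ and $s=1$ are isomorphic
over $T$. At $s=0$ we have the round ball of radius $M$ with the arcs of $g$.
At $s=1$, applying $\varphi_y$ gives the round ball of radius $M$ with the arcs
of $f$. So a smooth family of diffeomorphisms of $D$ takes the arcs of $f$ to
those of $g$, up to increasing reparametrization. Now apply
Proposition~\ref{prop:diffeo}.
\end{proof}

\chapter{Assembling the Proof}\label{ch:proof}

\section{The Embeddings}

We want embeddings whose degenerations are easy to control. A convenient way to
get them is to start from a plane curve with a single multiple point, as in the
knot projections of~\cite{Ad}.

Fix $m\ge1$ and put $n=2m$. The parameter is
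$u=(a_j,b_j,\epsilon_j)_{1\le j\le n}\in\CC^{6m}$, where the $a_j$ and $b_j$
are $2n$ distinct points of $C$. Put
\[
P(t)=\prod_{j=1}^n(t-a_j)(t-b_j),\qquad R(t)=\prod_{c\in\Sigma}(t-c),
\]
and let $L$ be the polynomial of degree less than $2n$ with $L(a_j)=j$ and
$L(b_j)=j+\epsilon_j$. Define
\begin{equation}\label{eq:family}
f_u(t)=\left(\frac{P(t)}{R(t)},\;\frac{tP(t)}{R(t)},\;P(t)+L(t)\right).
\end{equation}

Away from the roots of $P$, the ratio of the second coordinate to the first
recovers $t$. At a root $c$ these two coordinates vanish, and their derivative
is a non-zero multiple of $(1,c)$. So $f_u$ is always an immersion, and it can
identify two points only if they are roots of $P$ at which $L$ takes the same
value. It has simple poles at the points of $\Sigma$ and a pole of order $2n$
at $\infty$. Thus it is proper, and the family has steady ends.

Let $\mathcal U\subset\CC^{6m}$ be the set of parameters for which, in
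addition, the $2n$ numbers $j$ and $j+\epsilon_j$ are distinct. This is the
complement of a hypersurface defined over $\QQ(\Sigma)$. For $u\in\mathcal U$,
the map $f_u$ is a proper injective immersion, and so an embedding.

In any compact subfamily, the arcs miss the point
$(1,1,0)/\sqrt2\in\partial D$ when $M$ is large. For if the first two
coordinates of $f_u(t)$ are equal and non-zero then $t=1$, and $f_u(1)$ is
bounded.

\section{Small Tori}

The following tori, familiar from the theory of iterated residues, can be made
to avoid any given hypersurface. Call a torus
\[
T_0=\{|a_j|=\alpha_j,\ |b_j|=\beta_j,\ |\epsilon_j|=\gamma_j
\text{ for all }j\}\subset\CC^{6m}
\]
\emph{small} if all its radii are positive, less than $1/2$, and less than
$|c|$ for every non-zero $c\in\Sigma$, and if
\begin{equation}\label{eq:radii}
\alpha_1<\alpha_2<\beta_1<\beta_2<\alpha_3<\alpha_4<\beta_3<\beta_4<\cdots
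<\beta_n .
\end{equation}
A small torus has dimension $6m$ and lies in $\mathcal U$.

\begin{lemma}\label{lem:torus}
Every dense Zariski open subset of $\CC^{6m}$ contains a small torus.
\end{lemma}
\begin{proof}
It suffices to avoid the zeros of one non-zero polynomial $H$. Take the radii
to be $\lambda^{\kappa_1},\dots,\lambda^{\kappa_{6m}}$, where the positive
exponents $\kappa_i$ are linearly independent over $\QQ$ and are ordered so
that~\eqref{eq:radii} holds for $0<\lambda<1$. Different monomials of $H$ then
have different orders in $\lambda$. For small $\lambda$, one of them is larger
in absolute value than all the others together, at every point of the torus.
\end{proof}

\begin{proposition}\label{prop:nonzero}
On any small torus $T_0$, the class $v(f)^m\in H^{6m}(T_0)$ is non-zero.
\end{proposition}
\begin{proof}
Fill in the $\epsilon_j$ circles, setting
\[
N_j=\{(a_j,b_j,\epsilon_j):|a_j|=\alpha_j,\ |b_j|=\beta_j,\
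|\epsilon_j|\le\gamma_j\}.
\]
Each $N_j$ is an oriented 4-manifold, and $T_0=\prod\partial N_j$. For
$u\in\prod N_j$, the only double points of $f_u$ are the pairs $\{a_j,b_j\}$
with $\epsilon_j=0$. Such a pair lies on the ray only when $a_j$ and $b_j$ are
positive real numbers. So $f_u$ is injective on the ray unless, for some $j$,
the $j$th component of $u$ is the single point
$\nu_j=(\alpha_j,\beta_j,0)\in N_j$.

Let $N_j'$ be $N_j$ with a small open ball about $\nu_j$ removed, and let $S_j$
be the boundary of that ball. The class $v(f)$ is defined on $\prod N_j'$. In
this space $T_0$ is homologous to $\pm\prod S_j$, since $\partial N_j$ and
$S_j$ cobound $N_j'$. It remains to evaluate $v(f)^m$ on $\prod S_j$.

Near $\nu_j$, write $a_j=\alpha_je^{i\theta}$ and $b_j=\beta_je^{i\theta'}$,
and use $w_j=(\theta,\theta',\epsilon_j)\in\RR^4$ as coordinates. Form the arcs
as in Section~\ref{sec:arcs}, with $t_0<\alpha_1$. I claim that they are a
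resolution in the sense of Definition~\ref{def:resolution}. We have just
checked property 1. For property 2, recall that $f_u(a_j)=(0,0,j)$ and
$f_u(b_j)=(0,0,j+\epsilon_j)$ for all $u$. So for small real $s$ and $s'$, the
linear part of $f_u(\alpha_j+s)-f_u(\beta_j+s')$ is
\[
(s-i\alpha_j\theta)\,f_\nu'(\alpha_j)-(s'-i\beta_j\theta')\,f_\nu'(\beta_j)
-\epsilon_j\,(0,0,1),
\]
where $\nu=(\nu_1,\dots,\nu_n)$. The first two coordinates of
$f_\nu'(\alpha_j)$ and $f_\nu'(\beta_j)$ are non-zero multiples of
$(1,\alpha_j)$ and $(1,\beta_j)$. The three vectors displayed are therefore a
basis of $\CC^3$, and the linear part is an isomorphism $\RR^6\to\CC^3$.

By~\eqref{eq:radii}, the double points numbered $2l-1$ and $2l$ are interlaced,
and no other pairs are. Proposition~\ref{prop:weight} gives
\[
v(f)=\sum_{l=1}^m\pm\,\sigma_{2l-1}\sigma_{2l},\qquad
v(f)^m=\pm\,m!\;\sigma_1\cdots\sigma_n
\]
on $\prod S_j$. So $v(f)^m$ takes the value $\pm m!$ on $T_0$.
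\end{proof}

\section{Counting Parameters}

An embedding of $C$ is \emph{defined over} a subfield $k\subset\CC$ if its
coordinates lie in $k(t)$. The next proposition says that no automorphism of
$\CC^3$ can eliminate any of the $6m$ parameters.

\begin{proposition}\label{prop:main}
Let $k_0\subset k\subset\CC$ be fields with $\Sigma\subset k_0$, and let the
coordinates of $u\in\CC^{6m}$ be algebraically independent over $k_0$. If $f_u$
is equivalent to an embedding $g$ defined over $k$, then $k$ has transcendence
degree at least $6m$ over $k_0$.
\end{proposition}
\begin{proof}
Suppose that $f_u=\varphi\circ g$ and that the transcendence degree is less
than $6m$. We may replace $k_0$ and $k$ by their algebraic closures in $\CC$.

First we turn the equation into an equation between families. Since $g$ is an
embedding, $t$ and $1/R(t)$ are polynomials over $k$ in its coordinates. Let
$A\subset k$ be the $k_0$-algebra generated by the coefficients of these
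polynomials and by those of $g$, written as a polynomial in $t$ and $1/R(t)$.
Let $B\subset\CC$ be generated by $A$, by the coefficients of $\varphi$ and
$\varphi^{-1}$, and by the values at $u$ of the functions in $k_0[\mathcal U]$.
Both are finitely generated domains over the algebraically closed field $k_0$.
So
\[
Y'=\operatorname{Spec}(A\otimes_{k_0}\CC),\qquad
Y=\operatorname{Spec}(B\otimes_{k_0}\CC)
\]
are irreducible complex varieties, and $\dim Y'<6m$. There are dominant maps
\[
Y'\longleftarrow Y\longrightarrow\mathcal U,
\]
the second because the coordinates of $u$ are independent. We have a family of
embeddings $g$ over $Y'$, the family $f$ over $\mathcal U$, and a family of
automorphisms $\varphi$ over $Y$. After pullback to $Y$ they satisfy
$f_y=\varphi_y\circ g_y$.

Shrink $Y'$ to a smooth affine dense open set on which $g$ has steady ends, and
replace $Y$ by the preimage of this set. Next replace $Y$ by the closure of a
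closed point of the generic fiber of $Y\to\mathcal U$. Now $Y$ is irreducible
of dimension $6m$, and still dominates $\mathcal U$. Let $Y^\circ\subset Y$ be
the open set given by Lemma~\ref{lem:critical}. Over some dense Zariski open
subset of $\mathcal U$, the map $Y^\circ\to\mathcal U$ is a finite unramified
covering. By Lemma~\ref{lem:torus} that subset contains a small torus $T_0$.
Let $T\subset Y^\circ$ be its preimage.

Pullback to a finite covering is injective on rational cohomology. So
$v(f)^m\ne0$ in $H^{6m}(T)$, by Proposition~\ref{prop:nonzero}. By
Proposition~\ref{prop:algebraic}, $v(g)=v(f)$ on $T$, and so $v(g)^m\ne0$.

But $g$ is pulled back from $Y'$. By the theorem of Andreotti and
Frankel~\cite{AF}, a smooth affine variety of complex dimension $d$ is
exhausted by compact manifolds with boundary, each with the homotopy type of a
CW complex of dimension at most $d$. Choose such a manifold $K\subset Y'$
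containing the image of $T$. Then $v(g)^m$ is pulled back from $H^{6m}(K)=0$, a
contradiction.
\end{proof}

\section{Proof of the Theorem}

\noindent\emph{Part 1.} Take $m=1$. A transcendence basis of $\CC$ over
$\QQ(\Sigma)$ has the cardinality of the continuum. Divide it into continuum
many disjoint 6-tuples, and let $u$ and $u'$ be two of them. If the images of
$f_u$ and $f_{u'}$ were equivalent, then $f_u$ would be equivalent to
$f_{u'}\circ\chi$ for some automorphism $\chi$ of $C$. Such a $\chi$ is a
M\"obius transformation, so $f_{u'}\circ\chi$ is defined over a field of
transcendence degree at most 3 over $k_0=\QQ(\Sigma,u')$. Since the coordinates
of $u$ are independent over $k_0$, this contradicts
Proposition~\ref{prop:main}.

\medskip\noindent\emph{Part 2.} Take $k_0=\QQ(\Sigma)$, and let the coordinates
of $u$ be algebraically independent over $k_0$. This excludes only countably
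many hypersurfaces. Let $F\subset\CC$ be the algebraic closure of $k_0(u)$, a
countable field. It suffices to show that if $f_u=\varphi\circ f_{u'}$ with
$u'\in\mathcal U$, then the coordinates of $u'$ lie in $F$.

Suppose some coordinate $c$ of $u'$ does not. Let $B\subset\CC$ be the
$F$-algebra generated by the coefficients of $\varphi^{\pm1}$ and the values at
$u'$ of the functions in $k_0[\mathcal U]$. Then $c$ is a non-constant function
on the irreducible $F$-variety $\operatorname{Spec}B$, so it takes all but
finitely many values in $F$. Choose an $F$-algebra homomorphism $B\to F$ that
sends $c$ to a rational number. Applying it to the equation
$f_u=\varphi\circ f_{u'}$ leaves the left side unchanged. It shows that $f_u$
is equivalent to some $f_{u''}$, where $u''\in\mathcal U$ has a rational
coordinate. The field $k_0(u'')$ has transcendence degree less than $6m$ over
$k_0$, which contradicts Proposition~\ref{prop:main}.

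\medskip\noindent\emph{Part 3.} Here $\Sigma=\{0\}$ and $R(t)=t$. Name the
roots of $P$ as $a_1,a_2,b_1,b_2$. These roots and the four values of $L$ at
them are algebraically independent over $\QQ$. An affine change of the third
coordinate makes $L(a_1)=1$ and $L(a_2)=2$. Adding the second coordinate to the
third then turns~\eqref{eq:example} into the embedding $f_u$
of~\eqref{eq:family}, with $m=1$ and with the coordinates of $u$ independent
over $\QQ$. Every parametrization of the hyperbola by $\CC^*$ has the form
$t\mapsto(\lambda t^{\pm1},\lambda^{-1}t^{\mp1},0)$, and so is defined over a
field of transcendence degree at most 1. By Proposition~\ref{prop:main}, none
of them is equivalent to $f_u$. \qed

\begin{thebibliography}{99}

\bibitem{AM} S.~S. Abhyankar and T.~T. Moh.
Embeddings of the line in the plane.
\emph{J. Reine Angew. Math.}, 276:148--166, 1975.

\bibitem{Ad} C.~Adams et al.
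Knot projections with a single multi-crossing.
\emph{J. Knot Theory Ramifications}, 24(3), 2015.

\bibitem{AF} A.~Andreotti and T.~Frankel.
The Lefschetz theorem on hyperplane sections.
\emph{Ann. of Math.}, 69:713--717, 1959.

\bibitem{BT} R.~Bott and C.~Taubes.
On the self-linking of knots.
\emph{J. Math. Phys.}, 35:5247--5287, 1994.

\bibitem{Bu} R.~Budney.
A family of embedding spaces.
\emph{Geom. Topol. Monogr.}, 13:41--83, 2008.

\bibitem{BCSS} R.~Budney, J.~Conant, K.~Scannell, and D.~Sinha.
New perspectives on self-linking.
\emph{Adv. Math.}, 191:78--113, 2005.

\bibitem{CCL} A.~Cattaneo, P.~Cotta-Ramusino, and R.~Longoni.
Configuration spaces and Vassiliev classes in any dimension.
\emph{Algebr. Geom. Topol.}, 2:949--1000, 2002.

\bibitem{Du} A.~Durfee.
Neighborhoods of algebraic sets.
\emph{Trans. Amer. Math. Soc.}, 276:517--530, 1983.

\bibitem{Fe} T.~Fedorov.
Zero-cycles and inequivalent embeddings of smooth affine varieties into affine
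space. arXiv:2612.48752.

\bibitem{FS} P.~Feller and I.~Stampfli.
Holomorphically equivalent algebraic embeddings. arXiv:1409.7319.

\bibitem{Hi} H.~Hironaka.
Resolution of singularities of an algebraic variety over a field of
characteristic zero, I, II.
\emph{Ann. of Math.}, 79:109--326, 1964.

\bibitem{Ka91} S.~Kaliman.
Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to
automorphisms of $k^n$.
\emph{Proc. Amer. Math. Soc.}, 113:325--334, 1991.

\bibitem{Ka15} S.~Kaliman.
Analytic extensions of algebraic isomorphisms.
\emph{Proc. Amer. Math. Soc.}, 143, 2015.

\bibitem{Kr} H.~Kraft.
Challenging problems on affine $n$-space.
\emph{Ast\'erisque}, 237:295--317, 1996.

\bibitem{Sh} A.~R. Shastri.
Polynomial representations of knots.
\emph{T\^ohoku Math. J.}, 44:11--17, 1992.

\bibitem{SY1} V.~Shpilrain and J.-T. Yu.
Embeddings of hypersurfaces in affine spaces. arXiv:math/0010211.

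\bibitem{SY2} V.~Shpilrain and J.-T. Yu.
Non-extendable isomorphisms between affine varieties. arXiv:math/0110232.

\bibitem{Sr} V.~Srinivas.
On the embedding dimension of an affine variety.
\emph{Math. Ann.}, 289:125--132, 1991.

\bibitem{Su} M.~Suzuki.
Propri\'et\'es topologiques des polyn\^omes de deux variables complexes, et
automorphismes alg\'ebriques de l'espace $\CC^2$.
\emph{J. Math. Soc. Japan}, 26:241--257, 1974.

\bibitem{Th} D.~Thurston.
Integral expressions for the Vassiliev knot invariants. arXiv:math/9901110.

\end{thebibliography}

\end{document}
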